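\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[T1]{fontenc}
\title{Poisson boundary and absolute continuity for random analytic diffeomorphisms of the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{Def}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\jj}{\mathsf{j}}

\begin{document}
\maketitle

\begin{abstract}
We study i.i.d.\ compositions $g_n$ of finitely many real-analytic diffeomorphisms of the circle, acting proximally and preserving no projective structure. Let $h$ be the entropy of the random walk and $\lambda$ its Lyapunov exponent. The stationary measure is known to be singular when $h<|\lambda|$. We prove that it is absolutely continuous, with a density in some $L^p$, $p>1$, whenever $h>|\lambda|$. There is no diophantine, algebraic, separation or smallness assumption, and no parameter is excluded. The main step is to identify the Poisson boundary of the walk: it is given by the limit of $g_n''/g_n'$. As an example, the stationary measure of any irrational rotation together with $x\mapsto x+\frac{a}{2\pi}\sin 2\pi x$ is absolutely continuous for every $0<a<\frac34$.
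\end{abstract}

\section{Statement of results}

\subsection{Entropy of random products of analytic diffeomorphisms}

Let $f$ be a random variable taking finitely many values among the orientation preserving real-analytic diffeomorphisms of $\T=\R/\Z$, and let $(f_t)_{t\in\Z}$ be independent copies of $f$. We write
$$g_{s,t}=f_t\circ\cdots\circ f_{s+1},\qquad g_n=g_{0,n}.$$
When $f$ is close to a diophantine random rotation, Malicet \cite{Ma20} expands the stationary measure $\mu$ and the Lyapunov exponent $\lambda$ in terms of the perturbation. The expansion of $\mu$ holds against smooth test functions, and leaves open whether $\mu$ has a density. Our aim is to decide this question, near rotations and far from them.

We denote by $|p-q|$ the distance on $\T$ and by $\|\cdot\|_k$ the $C^k$ norm. In $\|U-\Id\|_k$ we use the lift of $U$ closest to the identity. We set $Ng=g''/g'$, and $Sg=(Ng)'-\frac12(Ng)^2$ is the Schwarzian derivative. Shannon entropy is denoted by $H$, and the \emph{entropy of the walk} is $h=\lim \frac1nH(g_n)$. If the values of $f$ generate a free semigroup, then $h=H(f)$.

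\begin{Def}
We say that $f$ is \emph{proximal} if its values have no common fixed point and any two points of $\T$ can be brought arbitrarily close to each other by a composition of these values. We say that $f$ is \emph{projective} if there is an analytic function $Q$ on $\T$ such that $Sf+(Q\circ f)f'^2=Q$ almost surely.
\end{Def}

The projective systems to keep in mind are the analytic conjugates of random M\"obius maps. By a theorem of Antonov \cite{An}, a minimal system with no invariant probability measure is proximal unless it commutes with a nontrivial homeomorphism of finite order. The following facts are known.

\begin{prop}\label{known}
Let $f$ be proximal.
\begin{itemize}
\item For all $p,q$, almost surely $|g_n(p)-g_n(q)|\to0$ \cite{Ma17}. Hence there is a unique stationary measure $\mu=\E[f_*\mu]$, and it has no atom.
\item The exponent $\lambda=\E\int\ln f'\,d\mu$ is negative \cite{Cr,Ma17}.
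\item The dimension of $\mu$ is at most $h/|\lambda|$ (see \cite{HJX}). In particular $\mu$ is singular if $h<|\lambda|$.
\end{itemize}
\end{prop}

Almost surely, $g_n$ contracts the complement of one random point exponentially fast, and on this complement the limit
$$B=\lim_{n\to\infty}\frac{g_n''}{g_n'}$$
exists and is analytic (Section \ref{coord}). Our first theorem says that this function retains all the entropy of the walk.

\begin{thm}\label{poisson}
If $f$ is proximal and not projective, then $H(g_n\mid B)=o(n)$. Equivalently, by the entropy criterion of \cite{KV}, the law of $B$ is the Poisson boundary of the random walk $g_n^{-1}=f_1^{-1}\circ\cdots\circ f_n^{-1}$.
\end{thm}

Deroin \cite{De} identified the Poisson boundary with the circle for locally discrete groups. Theorem \ref{poisson} needs no discreteness. It fails in the projective case: for M\"obius maps $B$ is a function of the repelling point, so it carries entropy at most $|\lambda|$.

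\begin{rem}
For contracting systems on an interval, the function $B$ is the basic object of B\'ar\'any, Kolossv\'ary and Troscheit \cite{BKT}. They use it to show that exponential separation holds on an open and dense set of systems. Theorem \ref{poisson} implies that a weak form of exponential separation holds for \emph{every} system satisfying its assumptions: see Proposition \ref{decode}.
\end{rem}

\subsection{Absolute continuity of the stationary measure}

\begin{thm}\label{main}
Let $f$ be proximal and not projective. If $h>|\lambda|$, then $\mu$ is absolutely continuous. Its density belongs to $W^{s,1}(\T)$ for some $s>0$, hence to $L^p(\T)$ for some $p>1$.
\end{thm}

By Proposition \ref{known} the threshold is sharp.

For finitely supported $f$, earlier results on absolute continuity are of two kinds. Transversality gives it for almost every parameter in suitable families \cite{SSU,BPS}. For M\"obius maps with algebraic entries, it holds when $|\lambda|$ is small enough in terms of the entropy and of the arithmetic of the entries \cite{Bo12,BQ,Le,Ki}. The ratio $h/|\lambda|$ is known to govern the \emph{dimension} under exponential separation, by Hochman \cite{Ho} for affine systems and by Rapaport \cite{Ra} for analytic contracting systems. The separation assumption was recently removed in the affine case \cite{KK,OA}. We do not use these results.

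\begin{rem}
Nothing is claimed here when $h=|\lambda|$, when $f$ is projective, or when $f$ is not proximal.
\end{rem}

Since $|\lambda|\le\max\|\ln f'\|_0$, Theorem \ref{main} applies to every proximal non-projective $f$ whose values generate a free semigroup and are so close to rotations that $\|\ln f'\|_0<H(f)$. Here is an explicit family.

\begin{cor}
Let $\alpha$ be irrational and $0<a<\frac34$. Let $f$ be equal to $r_\alpha=\Id+\alpha$ or to $\phi(x)=x+\frac a{2\pi}\sin2\pi x$, each with probability $\frac12$. Then $\mu$ is absolutely continuous.
\end{cor}

\begin{proof}
The map $\phi$ attracts all points but one to a fixed point, so $f$ is proximal. An invariant $Q$ would be constant, and then $S\phi=Q(1-\phi'^2)$ would be entire, whereas it has poles. Also $|\lambda|\le-\frac12\ln(1-a)<\ln2$. It remains to check that the semigroup is free.

A word containing $\phi$ has complex critical points, so it is not a rotation. After cancelling the common letters applied first, a relation therefore gives an identity $G(\phi(z+\theta))=\tilde G(\phi(z))$ on $\C$. Here $\theta$ is a nonzero multiple of $\alpha$, and $G,\tilde G$ are entire and commute with $z\mapsto z+1$. As $\mathrm{Im}\,z\to+\infty$ we have $\phi'(z)\sim\frac a2e^{-2i\pi z}$. So, given $w\in\C$, there are points $z_k$ with $\mathrm{Im}\,z_k\to+\infty$ and $\phi(z_k+\theta)\in w+\Z$, and points $z_k'=z_k+o(1)$ with $\phi(z_k')=\phi(z_k)+1$. Then $\phi(z_k'+\theta)-\phi(z_k+\theta)$ tends to $\omega=e^{-2i\pi\theta}\notin\R$, and the identity yields $G(w+\omega)=G(w)+1$. Thus $G'$ is doubly periodic, hence constant, which forces $\omega=1$. This is a contradiction.
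\end{proof}

To prove Theorem \ref{poisson} we compare two trajectories with the same $B$. The diffeomorphism $U_t$ carrying one to the other at time $t$ respects two linearizing coordinates, one given by the past and one by the future. When $f$ is not projective, this leaves very few possibilities for $U_t$, even at a very fine resolution. We then cut time into long and short blocks. The long blocks have no more than their share of the entropy left over by $B$. Once they are known, a ping-pong argument recovers the short ones. So the leftover entropy is at most a proper fraction of itself, and vanishes. Revealing a small amount of extra information in order to identify a boundary is an idea used in \cite{CFFT}.

For Theorem \ref{main}, we deduce from $h>|\lambda|$ that $g_n(p)$ is still random below the scale $e^{\lambda n}$, even when the derivative is prescribed. This gives $\mu$ a local convolution structure. The Fourier transform of one factor decays on average, by the sum-product method of Bourgain and Dyatlov \cite{BD}. We use this twice: to show that $\mu$ has full dimension, and then to get a density. The last step follows an idea of Shmerkin \cite{Sh}.

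\section{Preliminaries}

From now on $f$ is proximal, $\chi=-\lambda$, and $H_0$ is the logarithm of the number of values of $f$. Propositions \ref{est} and \ref{lin} are standard, and are proved in the appendix.

\subsection{Contraction estimates}

\begin{prop}\label{est}
For every $\ep>0$ there are $C,c>0$ such that the following hold for all $p,q\in\T$ and $n,u\ge1$.
\begin{enumerate}
\item[(i)] $\P(|\ln g_n'(p)+\chi n|>\ep n)\le Ce^{-cn}$.
\item[(ii)] $\P(|g_n(p)-q|\le e^{-u})\le Ce^{-cu}$ if $u\le n$.
\item[(iii)] Outside an event of probability $Ce^{-cu}$, all the maps $g_t$, $t\ge0$, extend holomorphically to the disc of center $p$ and radius $e^{-u}$, and satisfy $|\ln g_t'-\ln g_t'(p)|\le1$ there.
\item[(iv)] Outside an event of probability $Ce^{-cn}$,
$$e^{-(\chi+\ep)n}|p-q|\le|g_n(p)-g_n(q)|\le e^{-(\chi-\ep)n}.$$
\item[(v)] Let $\mathcal O$ be an open set of pairs (point, word of length $l'$), of probability $P$ when the point has law $\mu$ and the word is independent of it. Let $l\geq 1$. Outside an event of probability $Ce^{-cn}$, we have $(g_t(p),f_{t+1},\dots,f_{t+l'})\in\mathcal O$ for a proportion at least $P-\ep$ of the times $t\in l\N$, $t<n$. Here $C,c$ also depend on $\mathcal O$ and $l$.
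\end{enumerate}
\end{prop}

\subsection{Linearizing coordinates}\label{coord}

We call $(f_s)_{s\le t}$ the past and $(f_s)_{s>t}$ the future at time $t$.

\begin{prop}\label{lin}
The random diffeomorphism $f^{-1}$ is proximal. There are stationary sequences of random points $x_t$, a function of the past with law $\mu$, and $y_t$, a function of the future with non-atomic law, such that $x_t=g_{s,t}(x_s)$ and $y_t=g_{s,t}(y_s)$. Almost surely the limits
$$z_t=\lim_{n}\frac{g_{t,t+n}-g_{t,t+n}(x_t)}{g_{t,t+n}'(x_t)},\qquad w_t=\lim_n\frac{g_{t-n,t}^{-1}-g_{t-n,t}^{-1}(y_t)}{(g_{t-n,t}^{-1})'(y_t)}$$
exist on $\T\setminus\{y_t\}$ and $\T\setminus\{x_t\}$ respectively, uniformly on a complex neighborhood of each compact subset. They are analytic diffeomorphisms onto $\R$, and
\begin{equation}\label{equi}
z_t\circ g_t=g_t'(x_0)\,z_0,\qquad w_t\circ g_t=g_t'(y_0)\,w_0 .
\end{equation}
Moreover $g_t'(x_0)$ and $1/g_t'(y_0)$ tend to $0$ exponentially fast.
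\end{prop}

Up to an affine map, $z_t$ depends only on the future and $w_t$ only on the past. We set $B_t=Nz_t$, so that $B=B_0$ and
\begin{equation}\label{cocycle}
B_0=Ng_t+g_t'\cdot B_t\circ g_t .
\end{equation}
By analytic continuation, the germ of $B$ at a point determines $z_0$ up to an affine map. It also determines $y_0$, which is the point where $z_0$ blows up.

\subsection{Entropy of the boundary}

By (\ref{cocycle}) and the chain rule, the mutual information of $g_n$ and $B$ is $n$ times that of $f_1$ and $B$ (see \cite{KV}). Hence there is $\gamma\ge0$ such that
\begin{equation}\label{gamma}
\gamma n\le H(g_n\mid B)\le\gamma n+o(n).
\end{equation}
Theorem \ref{poisson} states that $\gamma=0$. Given $J$, let $\jj_t\in\T\times\R^{J+1}$ consist of $x_t$ and the $J$-jet of $B_t$ at $x_t$.

\begin{lem}\label{partition}
For every $\ep>0$ and every large $l_0$, there are $J$ and a finite partition $\mathcal P$ of $\T\times\R^{J+1}$, whose boundary is negligible for the law of $\jj_0$, such that
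$$H(g_{l_0}\mid\mathcal P(\jj_0))\le(\gamma+\ep)l_0 .$$
\end{lem}

\begin{proof}
The point $x_0$ is independent of $(g_{l_0},B)$, and together with all the jets it determines $B$. Apply (\ref{gamma}) and the martingale convergence theorem to an increasing generating sequence of partitions into boxes with negligible boundary.
\end{proof}

\section{Proof of Theorem \ref{poisson}}

In this section $f$ is not projective.

\subsection{Two lemmas on vector fields}

The next lemma is the only place where this assumption is used.

\begin{lem}\label{trans}
Almost surely, no nonzero analytic vector field on $\T$ is polynomial both in the coordinate $z_0$ and in the coordinate $w_0$.
\end{lem}

\begin{proof}
Fix $J$, and let $\mathcal V_t$ be the space of analytic fields on $\T$ that are polynomial of degree at most $J$ in $z_t$ and in $w_t$. Then $\mathcal V_t=g_{t*}\mathcal V_0$. By ergodicity, if the lemma fails we may assume that $\mathcal V_0\ne0$ almost surely.

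In the coordinates $z_0,z_t$, the map $g_{t*}$ multiplies $z^i\partial_z$ by $g_t'(x_0)^{1-i}$. So $\mathcal V_t$, read in the coordinate $z_t$, converges to a space spanned by monomials. By stationarity, $\mathcal V_0$ is itself spanned by monomials. The monomial of lowest degree spans an equivariant line, and the same argument in the coordinate $w$ shows that this line is spanned by a monomial in $w_0$. Dropping the index $0$, we get
$$z^i\partial_z=c\,w^{i'}\partial_w .$$

On each of the two arcs from $x_0$ to $y_0$, $|z|$ increases from $0$ to $\infty$ while $|w|$ decreases from $\infty$ to $0$. Comparing the integrability of $dz/z^i$ and $dw/w^{i'}$ at the two ends leaves three cases: $i=0$ and $i'\ge2$; $i=i'=1$; $i\ge2$ and $i'=0$. In each case, integration gives $|w|=c'|z|^{-\beta}$ on the arc, with $\beta>0$. Hence
$$Sw=Sz+\frac{1-\beta^2}{2}\Big(\frac{z'}{z}\Big)^2,\qquad \Big(\frac{z'}z\Big)^2(x_0+u)=\frac1{u^2}+\frac{B(x_0)}u+O(1).$$
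The function $Sw$ depends only on the past, and $Sz$ is regular at $x_0$. So $\beta$ and $(1-\beta^2)B(x_0)$ are functions of the past.

Suppose that $\beta\ne1$ with positive probability. Since $B$ is independent of the past, $B(x)$ is then deterministic for $x$ in a set of positive $\mu$-measure. Two independent copies of $B$ therefore agree on an uncountable set, hence on an arc joining their two distinct exceptional points. This is impossible, because at an end of this arc one coordinate blows up and the other does not.

Thus $Sw=Sz$ on both arcs. These two functions glue into an analytic function $Q$ on $\T$. It is a function of the past and also of the future, so it is deterministic. By (\ref{equi}), $Sf+(Q\circ f)f'^2=Q$, which is excluded.
\end{proof}

\begin{lem}\label{expand}
There are $k_0$ and $C_1,C,c>0$ such that, for every $n$ and every smooth diffeomorphism $U$ with $0<\|U-\Id\|_{k_0}\le e^{-C_1n}$,
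$$\P\big(\|g_nUg_n^{-1}-\Id\|_{k_0}\le4\|U-\Id\|_{k_0}\big)\le Ce^{-cn}.$$
The same holds with $g_n^{-1}Ug_n$ in place of $g_nUg_n^{-1}$.
\end{lem}

\begin{proof}
We first claim that, for $k$ large, any nonzero $k$-jet of vector field at any point has probability at most $\frac13$ of being the jet of a field that is affine in $z_0$.

Suppose that for infinitely many $k$ there is a counterexample at a point $p_k$. An affine field is determined by its $1$-jet. So we can normalize the $1$-jets, and assume that they converge to a nonzero $1$-jet at a point $p$. For a future $\omega$, let $X^\omega$ be the field on $\T\setminus\{y_0(\omega)\}$ that is affine in $z_0$ and has this $1$-jet at $p$. With probability at least $\frac19$, two independent futures both match the $k$-th counterexample for infinitely many $k$, and then $X^\omega=X^{\omega'}$ near $p$. Fix $\omega'$ such that this happens for a set of $\omega$ of positive probability. For these $\omega$, the two fields agree on an arc ending at $y_0(\omega)$. An affine field on $\R$ is complete, so its flow does not reach $y_0(\omega)$ in finite time. Hence $X^{\omega'}$ vanishes at $y_0(\omega)$. But $X^{\omega'}$ has countably many zeros and $y_0$ has no atom. The claim follows.

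Fix such a $k$, and a jet $X$ of norm $1$ at a point $p$. Use the coordinates $z_0$ and $z_t$, renormalized at $p$ and $g_t(p)$. In them, $g_{t*}$ multiplies $z^i\partial_z$ by $g_t'(p)^{1-i}$. The jets of these changes of coordinates are tight, by Proposition \ref{est}(iii). So $\frac1t\ln\|g_{t*}X\|$ converges in probability to $(i-1)\chi$, where $i$ is the degree of $X$ in $z_0$. By the claim,
$$\lim_t\tfrac1t\,\E\ln\|g_{t*}X\|\ge\chi/3 .$$
By compactness of the set of pairs $(p,X)$, each pair has a bounded time $t$ at which the expectation is at least $1$. Concatenating these times, we find one $t$ for which $\inf_{p,X}\E\ln\|g_{t*}X\|>0$. Azuma's inequality then gives $\P(\|g_{n*}X\|\le5)\le Ce^{-cn}$, uniformly in $(p,X)$.

Finally let $X=U-\Id$, and take for $p$ a point where its jet has maximal norm. If $C_1$ is large, $g_nUg_n^{-1}-\Id$ differs from $g_{n*}X$ by at most $e^{C_1n}\|X\|_k^2\le\|X\|_k$ in $C^k$ norm. This proves the first statement. The second is the first one for $f^{-1}$; we take $k_0$ large enough for both.
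\end{proof}

\subsection{Trajectories with the same limit}

Two sequences $(f_t)$ and $(\tilde f_t)$, in the set of full measure where Proposition \ref{lin} holds, are called \emph{partners} if they have the same past at time $0$ and the same $B$. They then have the same $x_0,y_0,z_0,w_0$. Let $U_t=\tilde g_tg_t^{-1}$. By (\ref{equi}),
\begin{equation}\label{partners}
\tilde z_t\circ U_t=\frac{\tilde g_t'(x_0)}{g_t'(x_0)}\,z_t,\qquad \tilde w_t\circ U_t=\frac{\tilde g_t'(y_0)}{g_t'(y_0)}\,w_t .
\end{equation}
Given $\delta>0$, we set $\sigma_t=(\lfloor\delta^{-1}\ln g_t'(x_0)\rfloor,\lfloor\delta^{-1}\ln g_t'(y_0)\rfloor)$.

In the next statement, the point is that the number of values of $Z_t$ does not depend on $j$.

\begin{prop}\label{rigid}
Let $k,j\ge1$ and $\ep>0$. There is $\delta>0$ such that, for every large $l$, there is a stationary sequence $Z_t$ of functions of $(f_s)_{s\in\Z}$ with the following properties. It takes at most $e^{3H_0l}$ values. One of them, denoted by $*$, has probability at most $\ep$. If $t\ge l$ and two partners have the same $\sigma_{t-l},\sigma_t,\sigma_{t+l}$ and the same $Z_t\ne*$, then
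$$\|U_t-\Id\|_k\le e^{-jl}.$$
\end{prop}

\begin{proof}
Below, ``typically'' means outside an event of probability $\ep/10$.

\emph{A rough bound.} Typically we can choose, in a fixed finite list, two disjoint open arcs around $y_t$ and $x_t$. Call their complements $K^+$ and $K^-$. There is a deterministic $\rho>0$ such that typically $z_t$ and $w_t$ are holomorphic and injective on the complex $3\rho$-neighborhoods of $K^+$ and $K^-$, and lie in fixed compact sets of such functions. Let $\delta'>0$. Let $Z_t^0$ record the two arcs, and the cell of $(z_t,w_t)$ in a fine finite partition of these compact sets. If the partition is fine enough and $\delta$ is small enough, (\ref{partners}) shows that partners with the same $Z_t^0$ and $\sigma_t$ satisfy
\begin{equation}\label{rough}
U_t\text{ is holomorphic and }|U_t-\Id|\le\delta'\text{ on the strip }|\mathrm{Im}|\le\rho .
\end{equation}

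\emph{Improvement.} Let $Z_t$ consist of $f_{t-l+1},\dots,f_{t+l}$ and $Z_{t-l}^0,Z_t^0,Z_{t+l}^0$. We set $Z_t=*$ if one of the typical conditions, above or below, fails. Consider partners as in the statement, and write $U=U_t$, $X=U-\Id$. Let $\|X\|$ be the supremum of $|X|$ on the strip of (\ref{rough}).

Let $A=g_{t,t+l}$, $a=A'(x_t)$ and $z=(A-A(x_t))/a$. The partners share $A$, so $A\circ U=U_{t+l}\circ A$. On the $\rho$-neighborhood of $K^+$ this reads
$$z\circ U-z=a^{-1}(U_{t+l}-\Id)(A(x_t)+az).$$
For large $l$, typically $z$ is close to $z_t$ and $a\le e^{-\chi_0l}$, for some $\chi_0>0$ depending only on $f$. Fix $J$ with $J\chi_0>j$. By (\ref{rough}) at time $t+l$ and Taylor's formula, the right side is a polynomial of degree at most $J$ in $z$, up to $O(a^J)$. The left side is $z'X+O(\|X\|^2)$. So on this neighborhood
$$X=X^++O(\|X\|^2+e^{-J\chi_0l}),$$
where the field $X^+$ is polynomial of degree at most $J$ in $z$.

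The same argument with $g_{t-l,t}^{-1}$ gives the same estimate on the $\rho$-neighborhood of $K^-$, with a field $X^-$ that is polynomial in a coordinate $w$ close to $w_t$.

Fields that are polynomial in $z_t$ and $w_t$ respectively, and agree on $K^+\cap K^-$, glue into an analytic field on $\T$. By Lemma \ref{trans} they vanish. These spaces of fields are finite dimensional, and $z\to z_t$, $w\to w_t$ in probability as $l\to\infty$. So, typically, the suprema of $X^\pm$ on the two neighborhoods are at most $C\sup_{K^+\cap K^-}|X^+-X^-|$, with $C$ independent of $l$ and $\delta'$. Therefore
$$\|X\|\le C'\big(\|X\|^2+e^{-J\chi_0l}\big),$$
with $C'$ independent of $l$ and $\delta'$. Choosing $\delta'\le1/(2C')$ gives $\|X\|\le2C'e^{-J\chi_0l}$, and Cauchy's estimates conclude.
\end{proof}

\subsection{Conclusion}

Assume that $\gamma>0$. Let $\pi_0=\gamma/(2H_0)$, and choose an integer $L$ with $cL\pi_0>4H_0+4$, where $c$ is given by Lemma \ref{expand}. Next choose $\ep>0$ small in terms of $\gamma$ and $L$, and take $l_0,J,\mathcal P$ from Lemma \ref{partition}. Then choose a large constant $K$, then a large multiple $n$ of $l_0$. Finally let $q\to\infty$.

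We cut time at $t_i=i(L+1)n$ and $t_i'=t_i+Ln$, up to $T=t_q$. The \emph{long} and \emph{short} blocks are
$$V_i=g_{t_i,t_i'},\qquad u_i=g_{t_i',t_{i+1}}\qquad(0\le i<q).$$

Apply Proposition \ref{rigid} with $k=\max(k_0,J+2)$, and with a probability of $*$ at most $\ep$ and as small as we need. At the times $t_i,t_i'\in(0,T)$ we use $l=\lfloor\ep n\rfloor$, and $j$ so large that $e^{-jl}\le e^{-Kn}$. At time $T$ we use $l=\lfloor\ep q\rfloor$, and $j$ so large that $e^{-jl}\le e^{-KT}$. Let $\mathbf Z$ collect all the variables $Z$ and $\sigma$ involved. Between two consecutive times, the increment of $\sigma$ takes $O(n^2)$ values, with a constant independent of $n$. The three values of $\sigma$ attached to $T$ have entropy $O(\ln q)$. Hence $H(\mathbf Z)=O(\ep nq)$, with a constant depending only on $f$.

Let $\mathcal B$ be generated by $\mathbf Z$, $B$ and the past at time $0$. Two trajectories that are conditionally independent given $\mathcal B$, or given a larger $\sigma$-algebra, are partners with the same $\mathbf Z$. By (\ref{gamma}),
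\begin{equation}\label{budget}
\gamma(L+1)nq\le O(\ep nq)+\sum_iH(V_i\mid\mathcal B)+\sum_iH(u_i\mid\mathcal B,(V_{i'})_{i'<q}).
\end{equation}

\begin{lem}\label{long}
$H(V_i\mid\mathcal B)\le(\gamma+2\ep)Ln$.
\end{lem}

\begin{proof}
Take a partner that is conditionally independent given $\mathcal B$. Conditioning on it does not change the entropy. With $U=U_{t_i}$ we have $\tilde x_{t_i}=U(x_{t_i})$ and $B_{t_i}=NU+U'\cdot\tilde B_{t_i}\circ U$. So, unless $Z_{t_i}=*$, the partner gives $\jj_{t_i}$ with an error $O(e^{-Kn}(1+|\jj_{t_i}|))$.

Let $t_i\le t<t_i'$. Once $g_{t_i,t}$ is known, (\ref{cocycle}) gives $\jj_t$ with an error at most $e^{C_JLn}$ times larger. We choose $K>C_JL+1$. Since the boundary of $\mathcal P$ is negligible, $\mathcal P(\jj_t)$ can then be guessed with an arbitrarily small probability of error. By Fano's inequality, its conditional entropy is at most $\ep$.

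Now reveal the blocks $g_{t,t+l_0}$ composing $V_i$ one after the other. By Lemma \ref{partition}, each costs at most $(\gamma+\ep)l_0+\ep$.
\end{proof}

\begin{lem}\label{short}
Take a partner that is conditionally independent given $\mathcal B$ and all the $V_i$. For $q$ large, $\frac1q\sum_i\P(u_i\ne\tilde u_i)\le\pi_0+6\ep$.
\end{lem}

\begin{proof}
Write $|U|=\|U-\Id\|_{k_0}$. The sequence $U_t$ satisfies $U_0=\Id$ and
\begin{equation}\label{rec}
U_{t_i'}=V_iU_{t_i}V_i^{-1},\qquad U_{t_{i+1}}=\tilde u_iU_{t_i'}u_i^{-1}.
\end{equation}
The short blocks take finitely many values. So there is $\theta>0$, depending on $n$ but not on $q$, such that $u_i\ne\tilde u_i$ implies $\max(|U_{t_i'}|,|U_{t_{i+1}}|)\ge\theta$.

Call $V_i$ \emph{active} if $\theta\le\max(|U_{t_i}|,|U_{t_i'}|)\le e^{-Kn}$. Call $i\le q-2$ \emph{clean} if $Z\ne*$ at the times $t_i,t_i',t_{i+1},t_{i+1}'$; there is no condition at time $0$. If $i$ is clean and $u_i\ne\tilde u_i$, then $V_i$ or $V_{i+1}$ is active. The expected proportion of indices that are not clean is at most $4\ep+1/q$, and $\P(Z_T=*)\le\ep$. It is therefore enough to show that the following event $\mathcal E$ has probability tending to $0$: $Z_T\ne*$, and at least $\pi_0q/2$ long blocks are active.

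Fix deterministic sequences $(u_i)$ and $(\tilde u_i)$, and let the $V_i$ be independent copies of $g_{Ln}$. Let $U^+$ and $U^-$ be the solutions of (\ref{rec}) with $U_0^+=\Id$ and $U_T^-=\Id$. Call $i$ \emph{forward} if
$$0<|U^+_{t_i}|\le2e^{-Kn}\quad\text{and}\quad|U^+_{t_i'}|\le4|U^+_{t_i}|,$$
and \emph{backward} if
$$0<|U^-_{t_i'}|\le2e^{-Kn}\quad\text{and}\quad|U^-_{t_i}|\le4|U^-_{t_i'}|.$$
Now $U_{t_i}^+$ depends only on the earlier long blocks, and $U_{t_i'}^-$ only on the later ones. We choose $K>C_1L+1$, and apply Lemma \ref{expand}, conditioning forward or backward in time. The probability of having $\pi_0q/4$ forward indices, or $\pi_0q/4$ backward indices, is at most
$$2^{q+1}(Ce^{-cLn})^{\pi_0q/4}.$$
There are at most $e^{H_0nq}$ sequences $(\tilde u_i)$. By the choice of $L$, for $n$ large, the probability that this happens for some $(\tilde u_i)$ tends to $0$, uniformly in $(u_i)$.

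But this does happen on $\mathcal E$. Indeed $U=U^+$, and $U_t=\tilde g_{t,T}^{-1}U_Tg_{t,T}$ with $|U_T|\le e^{-KT}$. For $K$ large this gives $\|U_t-U_t^-\|_{k_0}\le e^{-T}$, which is less than $\theta/10$ for large $q$. So an active block is forward if $|U_{t_i'}|\le|U_{t_i}|$, and backward otherwise.
\end{proof}

By Lemma \ref{short} and Fano's inequality, the last sum in (\ref{budget}) is at most $q\ln2+(\pi_0+6\ep)H_0nq$. Using Lemma \ref{long} and dividing by $nq$, we obtain
$$\gamma(L+1)\le\gamma L+\frac\gamma2+O(L\ep)+\frac{\ln2}n .$$
This is false for $\ep$ small and $n$ large. Hence $\gamma=0$, and Theorem \ref{poisson} is proved. \qed

\section{Proof of Theorem \ref{main}}

We now assume that $f$ is not projective and that $h>\chi$.

\subsection{Recovering the maps from a jet}

Given $l_0$ and $d\in l_0\N$, the \emph{block sequence} on $[0,d]$ is $(g_{t,t+l_0})_{t\in l_0\N,\,t<d}$.

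\begin{prop}\label{decode}
For every $\ep>0$ there are $l_0,J_0,K,C,c$ with the following property. To each $d\in l_0\N$, $p\in\T$ and $v\in\R^{J_0+1}$ one can attach a list of at most $e^{\ep d}$ block sequences, in such a way that, for all $n\ge2d$, outside an event of probability $Ce^{-cd}$:
\begin{enumerate}
\item[(a)] the block sequence on $[0,d]$ has probability at most $e^{-(h-\ep)d}$;
\item[(b)] it belongs to the list attached to $(d,p,v)$, for every $v$ within $e^{-Kd}$ of the $J_0$-jet of $Ng_n$ at $p$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) is a large deviation estimate for an i.i.d.\ sum, since $H(g_{l_0})\ge hl_0$.

For (b), let $\eta>0$ be small. Apply Lemma \ref{partition} with $\gamma=0$, with $\eta^2$ in place of $\ep$, and with $l_0\ge1/\eta$; call $J_0$ the order of the jets. For a cell $P$, let $\mathcal L(P)$ be the set of values of $g_{l_0}$ of conditional probability at least $e^{-\eta l_0}$. By Markov's inequality, $g_{l_0}\in\mathcal L(\mathcal P(\jj_0))$ with probability at least $1-\eta$. Choose $\delta>0$ such that, with probability at least $1-\eta$, the point $\jj_0$ is at distance more than $4\delta$ from the complement of its cell. Write $p_t=g_t(p)$.

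There is $D$ such that, outside an event of probability $Ce^{-cd}$, all but a proportion $\eta$ of the times $t\in l_0\N$, $t<d$, satisfy
\begin{equation}\label{pliss}
g_{t,t+k}'(p_t)\le De^{-\chi k/2}\quad\text{for all }k\ge0 .
\end{equation}
Indeed, cut $[0,2d]$ into intervals of a large fixed length. By Proposition \ref{est}(i), outside such an event, the average of $\ln f_{t+1}'(p_t)$ is at most $-\frac34\chi$ on all but a very small proportion of them. The maximal inequality on $\Z$ then gives (\ref{pliss}) for $t+k\le2d$. For $t+k>2d$ we use Proposition \ref{est}(i) directly.

If $l'\ge l_0$ is large, (\ref{pliss}) and the distortion estimate of the appendix imply that, for $n\ge t+l'$, the $J_0$-jets of $Ng_{t,n}$ and $Ng_{t,t+l'}$ at $p_t$ differ by at most $\delta$. Consider the following open condition: the pair formed by $p_t$ and the jet of $Ng_{t,t+l'}$ is at distance more than $2\delta$ from the complement of its cell $P$, and $g_{t,t+l_0}\in\mathcal L(P)$. For $l'$ large its stationary probability is at least $1-3\eta$. By Proposition \ref{est}(v), outside an event of probability $Ce^{-cd}$, this condition and (\ref{pliss}) both hold at all but a proportion $5\eta$ of the times.

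We now describe the block sequence from left to right. First specify the exceptional times and the blocks at those times. At any other time $t$, the map $g_t$ is already known. So $v$ gives the jet of $Ng_{t,n}$ at $p_t$ with an error at most $e^{C_{J_0}d-Kd}\le\delta$, if $K$ is large. This identifies $P$, and leaves at most $e^{\eta l_0}$ choices for the next block. The list has at most $2^{d/l_0}e^{5\eta H_0d}e^{\eta d}\le e^{\ep d}$ elements.
\end{proof}

Taking $\ep<h/3$ and combining (a) and (b), we get constants such that, for all $p,v$ and $n\ge2d$,
\begin{equation}\label{jetfrost}
\P\big(\text{the $J_0$-jet of $Ng_n$ at $p$ is within $e^{-Kd}$ of }v\big)\le Ce^{-cd}.
\end{equation}

\subsection{Fourier decay for the derivative}

\begin{lem}\label{collision}
Let $1\le u\le l$, let $a,b_0,b_1$ be independent copies of $g_l$, and let $p\in\T$. Then
$$\P\big(|\ln(ab_0)'(p)-\ln(ab_1)'(p)|\le e^{-u}\big)\le Ce^{-cu}.$$
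\end{lem}

\begin{proof}
Let $J=J_0+1$, with $J_0$ as in (\ref{jetfrost}), and take more copies $b_2,\dots,b_J$. By Jensen's inequality, it suffices to bound the probability that the inequality holds for all the pairs $(b_0,b_j)$.

Write $a=a_2a_1$, where $a_1$ consists of the first $\lfloor\ep u\rfloor$ maps. Let $\ell=e^{-\chi\ep u}$, where $\ep\le\frac12$ is so small that $\ell^{2J+2}\ge e^{-u}$. Set $q_j=a_1b_j(p)$ and $\varphi=\ln a_2'$. By Proposition \ref{est}, outside an event of probability $Ce^{-cu}$, the mutual distances of the $q_j$ lie in $[\ell^2,\ell^{3/4}]$, and the first $J+1$ derivatives of $\varphi$ are $O(\ell^{-1/4})$ on the $\ell^{3/4}$-neighborhood of $q_0$.

Condition on $a_1$ and the $b_j$. Our event prescribes the differences $\varphi(q_j)-\varphi(q_0)$ up to $e^{-u}$. Taking divided differences, it prescribes the $J_0$-jet of $\varphi'=Na_2$ at $q_0$ up to $O(\ell^{1/2})$. We conclude by (\ref{jetfrost}), with $d$ a small multiple of $u$.
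\end{proof}

We use Bourgain's theorem on multiplicative convolutions \cite{Bo10}, in the form of \cite[Proposition 3.2]{BD}. \emph{For every $\delta_1>0$ there are $k$ and $\ep_2>0$ with the following property. Let $\nu_1,\dots,\nu_k$ be measures of mass at most $1$ on $[\frac12,2]$, and let $|\eta|\ge1$. Suppose that $\nu_j\otimes\nu_j(|x-y|\le\sigma)\le\sigma^{\delta_1}$ for all $j$ and all $\sigma\in[|\eta|^{-1},|\eta|^{-\ep_2}]$. Then}
$$\Big|\int e^{2i\pi\eta x_1\cdots x_k}\,d\nu_1(x_1)\cdots d\nu_k(x_k)\Big|\le C(\delta_1)|\eta|^{-\ep_2}.$$

\begin{prop}\label{fourier}
There are $k$ and $\ep_1>0$ such that the following holds for large $r$. Let $l=\lceil(6+30/\chi)r\rceil$, let $V$ be a copy of $g_{(2k+1)l}$, and let $a$ be the composition of its last $l$ maps. Let $p\in\T$ and $\Lambda=e^{\chi(2k+1)l}V'(p)$. If $\zeta$ is a function of $a$ with $e^{r/2}\le|\zeta|\le e^{5r}$, then
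$$\E\,\big|\E[e^{i\zeta/\Lambda}\mid a]\big|\le e^{-\ep_1r}.$$
\end{prop}

\begin{proof}
We follow the scheme of \cite{BD}. Take $k,\ep_2$ corresponding to $\delta_1=c/2$, with $c$ from Lemma \ref{collision}. Write $V=a_kb_k\cdots a_1b_1a_0$ with factors of length $l$, so that $a=a_k$. Let
$$\Lambda_0=e^{\chi l}a_0'(p),\qquad\Lambda_j=e^{2\chi l}(a_jb_j)'(a_{j-1}(p))\quad(1\le j\le k).$$
By Proposition \ref{est}, outside an event of exponentially small probability in $r$, we have $\Lambda=\Lambda_0\cdots\Lambda_k(1+O(e^{-7r}))$ and $|\ln\Lambda_j|\le r/(10k+10)$ for all $j$.

Given the $a_j$, the variables $\Lambda_1,\dots,\Lambda_k$ are independent. Split the law of each $1/\Lambda_j$ into dyadic pieces, and rescale each piece to $[1,2]$. We get $O(r^k)$ integrals of the above form, with $e^{r/4}\le|\eta|\le e^{6r}$. By Lemma \ref{collision} and Markov's inequality, the non-concentration hypothesis holds for all $\sigma\in[e^{-6r},e^{-\ep_2r/4}]$, except for a set of $(a_j)$ of exponentially small probability. Each integral is then $O(e^{-\ep_2r/4})$.
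\end{proof}

\subsection{Randomness below the scale of contraction}

In the rest of the proof, $d$ is a large parameter and all lengths are proportional to $d$. An event is \emph{overwhelming} if its complement has probability at most $e^{-cd}$ for some $c>0$. A small constant $\ep_0>0$ is chosen after all the other ones. We write $X\lesssim Y$ if $X\le e^{C\ep_0d}Y$ with $C$ independent of $\ep_0$, and $X\approx Y$ if $X\lesssim Y\lesssim X$. We denote by $[x]_\rho$ the arc containing $x$ in the partition of $\T$ into $\lceil1/\rho\rceil$ equal arcs.

\begin{prop}\label{window}
For every $D\ge1$ there are integers $l_0,M$ and constants $\varrho,\kappa>0$ with the following property. Let $d\in l_0\N$ be large, $n=Md$, $r=\varrho d$, $r\le s\le Dr$, $\rho=e^{-\chi n-s}$ and $p\in\T$. For $m\le n$ let
$$Y_m=\big(g_m,\ \lfloor e^{2s}\ln g_{m,n}'(g_m(p))\rfloor,\ [g_n(p)]_{\rho e^r}\big).$$
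Call $m$ \emph{good} if the value taken by $[g_n(p)]_\rho$ has conditional probability at most $e^{-\kappa r}$ given $Y_m$. Then, with overwhelming probability, there is a good $m\in d\N$ with $5s/\chi\le m\le n$.
\end{prop}

\begin{proof}
We show that if no $m$ is good, then the whole trajectory can be described with little more than $\chi n$ units of information.

\emph{Constants.} Let $\ep=(h-\chi)/10$, and take $l_0,J_0,K$ from Proposition \ref{decode}. Let $R$ be a large integer, depending on $J_0$ and $\ep$. Set $J=2R$, $\varrho=2J\chi$ and $\kappa=\ep/(\varrho(J+1))$. Choose an integer $M_1$ with $\chi M_1\ge\max(K,D\varrho)$, and put
$$M=RM_1,\qquad n_1=M_1d,\qquad\ell=e^{-\chi n_1},\qquad m_0=(J_0+5)n_1 .$$
Thus $\ell\le\min(e^{-s},e^{-Kd})$ and $\ell^J\le\rho$. Below, $m$ ranges over the multiples of $d$ in $[m_0,n]$. Let $\mathcal A$ be the event that none of them is good, and let $P=\P(\mathcal A)$.

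\emph{Auxiliary trajectories.} For each $m$ and each $0\le j\le J$, form a new trajectory by replacing $f_1,\dots,f_{m-n_1}$ with independent copies. Let $q_{m,j}$ be the position of $p$ at time $m$ on this trajectory.

The part of $\mathcal A$ on which $\P(\mathcal A\mid f_t,\ t>m-n_1)\le P/2M$ has probability at most $P/2M$. So, with probability at least $\frac P2(\frac P{2M})^{M(J+1)}$, all the auxiliary trajectories belong to $\mathcal A$. It suffices to show that this last event is exponentially unlikely.

Write $p_m=g_m(p)$, $G_m=g_{m,n}$, and let $I_m$ be the interval of center $p_m$ and radius $\ell e^{\ep_0d}$. By Propositions \ref{est} and \ref{decode}, the following hold with overwhelming probability.
\begin{itemize}
\item For $m\le m'$, the map $g_{m,m'}$ is holomorphic on the disc of center $p_m$ and radius $e^{-\ep_0d}$, with derivative of modulus $\approx e^{-\chi(m'-m)}$.
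\item The points $q_{m,0},\dots,q_{m,J}$ lie in $I_m$, at mutual distances $\gtrsim\ell$.
\item For $m\le n-2d$, Proposition \ref{decode}(b) holds for $G_m$ at $p_m$.
\item The block sequence on $[0,n]$ has probability at most $e^{-(h-\ep)n}$.
\end{itemize}
By the first item, $G_m$ differs by $\lesssim\ell^{J+1}\le\rho$ on $I_m$ from its Taylor polynomial of degree $J$.

Fix the auxiliary maps. We count the block sequences on $[0,n]$ for which these four items hold and all the auxiliary trajectories belong to $\mathcal A$. At stage $m$, we shall have specified the block sequence on $[0,m]$ and a polynomial $P_m$ of degree at most $J$ such that
\begin{equation}\label{stage}
|G_m-P_m|\lesssim\rho\quad\text{on }I_m .
\end{equation}

\emph{First stage.} There are at most $e^{H_0m_0}$ choices for the blocks, and $O(1/\rho)$ choices for the constant term of $P_{m_0}$. The coefficient of degree $i\ge1$ has size $\lesssim e^{-\chi(n-m_0)}$ and is needed up to $\rho\ell^{-i}$. This gives $\lesssim\max(1,\ell^{\,i-J_0-6})$ choices. The total is $\lesssim e^{\chi n+C(J_0)n_1}$, which is at most $e^{(\chi+\ep)n}$ if $R$ is large.

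\emph{From $m$ to $m'=m+d$, for $m\le n-2d$.} There are three steps.

(1) By (\ref{stage}), $G_m^{(i)}(p_m)$ is known with an error $\lesssim\rho\ell^{-i}$. For $i\le J_0+2$, this error is $\lesssim\ell^3G_m'(p_m)$. So the $J_0$-jet of $NG_m$ at $p_m$ is known up to $e^{-Kd}$. This leaves at most $e^{\ep d}$ choices for the block sequence on $[m,m']$.

(2) Now $G_{m'}=G_m\circ g_{m,m'}^{-1}$ is known with an error $\lesssim\rho$ on an interval of length $\gtrsim\ell e^{-\chi d}$ around $p_{m'}$. We extrapolate with polynomials of degree $J$. On all of $I_{m'}$, this gives $G_{m'}$ with an error $\lesssim\rho e^{J\chi d}=\rho e^{r/2}$. It also gives $G_{m'}'$ with an error $\lesssim\rho e^{r/2}/\ell$, that is, with a relative error $\lesssim\ell^4\le e^{-4s}$. So, for each of the $J+1$ auxiliary trajectories attached to $m'$, there are $O(1)$ possible values of $Y_{m'}$.

(3) On these trajectories $m'$ is not good. Given $Y_{m'}$, there are therefore at most $e^{\kappa r}$ choices for $[G_{m'}(q_{m',j})]_\rho$. Lagrange interpolation at the points $q_{m',j}$ then gives a polynomial $P_{m'}$ satisfying (\ref{stage}).

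\emph{Total.} The last $d$ maps can be chosen in at most $e^{H_0d}\le e^{\ep n}$ ways. So the number of block sequences is at most
$$e^{(\chi+\ep)n}\cdot e^{\ep n}\cdot(Ce^{\kappa r})^{(J+1)M}\cdot e^{\ep n}\le e^{(\chi+5\ep)n}.$$
Each has probability at most $e^{-(h-\ep)n}$, so together they have probability at most $e^{-4\ep n}$.
\end{proof}

\subsection{Conclusion}

Call $\beta\in(0,1]$ \emph{admissible} if there are $C,c>0$ such that, for all $t\ge0$,
$$\mu\big\{x:\ \mu([x-e^{-t},x+e^{-t}])>e^{-(1-\beta)t}\big\}\le Ce^{-ct}.$$
The value $\beta=1$ is admissible.

Take $k$ and $l=l(r)$ as in Proposition \ref{fourier}, and let $s=r+\chi(2k+2)l$. Choose $D$ such that $s\le Dr$ for large $r$, and apply Proposition \ref{window}. Set $\rho_0=\rho e^r=e^{-\chi(n+(2k+2)l)}$. Decreasing $\ep_1$, we assume that $\ep_1\le\kappa$. We write $\hat\pi(\xi)=\int e^{-i\xi x}d\pi(x)$.

\begin{lem}\label{model}
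Let $\beta$ be admissible. There are random points $X$ and $X'$, with $X$ of law $\mu$, such that $|X-X'|\le\rho_0e^{-5r}$ with overwhelming probability. Up to a measure of exponentially small mass, the law of $X'$ is an integral, of bounded total weight, of images of measures $\pi$ on $\R$ by maps $x\mapsto\mathrm{const}+\rho_0x$. Each $\pi$ is carried by an interval of length $\lesssim1$, and on average over $\pi$,
\begin{equation}\label{L2}
\int_{|\xi|\le e^{2r}}|\hat\pi|^2\lesssim e^{2\beta r},\qquad\int_{e^{2r}\le|\xi|\le e^{4r}}|\hat\pi|^2\lesssim e^{(4\beta-\ep_1)r}.
\end{equation}
\end{lem}

\begin{proof}
Let $x$ have law $\mu$, let $W$ be a copy of $g_l$, and let $V,a$ be as in Proposition \ref{fourier}. Take $x,W,V$ independent of each other and of $f_1,\dots,f_n$. By stationarity, $X=g_nVW(x)$ has law $\mu$.

Let $m$ be the first good index given by Proposition \ref{window}. The variable $Y_m$ determines a number $G$ equal to $g_{m,n}'(g_m(p))$ up to a relative error $O(e^{-2s})$. Set
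$$A=e^{\chi n}G\,g_m'(a(p)),\quad\Lambda=e^{\chi(2k+1)l}V'(W(p)),\quad\sigma=e^{\chi l}(W(x)-W(p)).$$
Differences of nearby points of $\T$ are regarded as small real numbers.

By Proposition \ref{est}, with overwhelming probability we have $A\approx1$, $\Lambda\approx1$ and $|\sigma|\lesssim1$, and the following two approximations hold. First, let $v=VW(x)$. Since $|g_m(v)-g_m(p)|\lesssim e^{-\chi m}\le e^{-5s}$, linearizing $g_{m,n}$ gives
$$X=g_n(p)+G\,(g_m(v)-g_m(p))$$
with an error $\lesssim e^{-\chi n-2s}\le\rho_0e^{-6r}$. Second, $|W(x)-W(p)|$ and $|VW(p)-a(p)|$ are $\lesssim e^{-\chi l}\le e^{-30r}$. Linearizing $g_mV$ at $W(p)$ gives
$$G\,(g_m(v)-g_mVW(p))=\rho_0A\Lambda\sigma$$
with an error $\lesssim\rho_0e^{-30r}$. So $X$ is within $\rho_0e^{-5r}$ of
$$X'=\mathrm{const}+\rho_0(\tau+A\Lambda\sigma).$$
Here $\rho_0\tau\in[0,\rho_0]$ is the position of $g_n(p)$ in the arc $[g_n(p)]_{\rho_0}$, and the constant depends only on $m,Y_m,V,W$.

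Fix $m$, and condition on $Y_m,V,W$. Then $A$ and $\Lambda$ are fixed, and $\tau$ and $\sigma$ are independent. We discard the cases where $A\approx1$ or $\Lambda\approx1$ fails.

Let $\theta$ be the conditional law of $\tau$, restricted to the event that $m$ is the first good index. It depends only on $m$ and $Y_m$, and gives mass $O(e^{-\kappa r})$ to each interval of length $e^{-r}$.

Let $\nu$ be the conditional law of $\sigma$, restricted to the points $x$ such that $|\sigma|\lesssim1$, $W'\gtrsim e^{-\chi l}$ on the $e^{-\ep_0d}$-neighborhood of $x$, and $\mu([x-e^{-u},x+e^{-u}])\le e^{-(1-\beta)u}$ for $u\in\{2r,4r\}$. It depends only on $W$, and the mass discarded is exponentially small on average. For these two values of $u$, the retained points $x$ for which $\sigma$ lies in a given interval of length $e^{-u}$ form a set of diameter $\lesssim e^{-u}$. So this interval has $\nu$-mass $\lesssim e^{-(1-\beta)u}$, and
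\begin{equation}\label{nuL2}
\int_{|\xi|\lesssim e^u}|\hat\nu(\xi)|^2d\xi\lesssim e^{\beta u}.
\end{equation}

We define $\pi$ by $\hat\pi(\xi)=\hat\theta(\xi)\hat\nu(A\Lambda\xi)$. The first estimate in (\ref{L2}) follows from (\ref{nuL2}). For the second, we change variables and use (\ref{nuL2}) again. It then suffices to show that, for $e^{2r}\lesssim|\xi|\lesssim e^{4r}$,
$$\E_V\Big[1_{A\approx1}\,|\hat\theta(\xi/(A\Lambda))|^2\Big]=\iint\E_V\Big[1_{A\approx1}\,e^{i\xi(\tau-\tau')/(A\Lambda)}\Big]d\theta(\tau)d\theta(\tau')=O(e^{-\ep_1r}).$$
The pairs with $|\tau-\tau'|\le e^{-r}$ contribute $O(e^{-\kappa r})$. For the other pairs we apply Proposition \ref{fourier} at the point $W(p)$, with $\zeta=\xi(\tau-\tau')/A$. This is allowed because $A$ depends on $V$ only through $a$.
\end{proof}

As $d$ ranges over $l_0\N$, we have $\ln(1/\rho_0)=\mathrm{const}\cdot d+O(1)$. So every small scale is comparable to $\rho_0e^{-4r}$ for some $d$, and also to $\rho_0e^{-3r}$ for some $d$.

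\begin{lem}\label{full}
Every $\beta\in(0,1]$ is admissible.
\end{lem}

\begin{proof}
Suppose that the infimum $\beta_*$ of the admissible numbers is positive. Let $\eta=\min(\beta_*/4,\ep_1/8)$, and let $\beta$ be admissible. Write $\mu(x,t)=\mu([x-t,x+t])$ and $\rho_1=\rho_0e^{-4r}$. Let $\rho_2\approx\rho_0$ be at least $10\rho_0$, and at least ten times the diameter of each of the measures composing the law of $X'$ in Lemma \ref{model}. Consider
$$\mathcal H=\big\{x:\ \mu(x,\rho_1)>e^{-4(1-\beta+\eta)r}\mu(x,\rho_2)\big\}.$$
Within an interval of length $\rho_2/4$, the set $\mathcal H$ contains $O(e^{4(1-\beta+\eta)r})$ points at mutual distances more than $2\rho_1$. So the $\rho_1$-neighborhood of $\mathcal H$ meets the support of each of these measures in a set covered by $O(e^{4(1-\beta+\eta)r})$ intervals of length $\rho_1$.

The sum of the squares of the $\pi$-masses of disjoint intervals of length $e^{-4r}$ is $O(e^{-4r}\int_{|\xi|\le e^{4r}}|\hat\pi|^2)$. By the Cauchy--Schwarz inequality and (\ref{L2}), the probability $\mu(\mathcal H)=\P(X\in\mathcal H)$ is therefore, up to an exponentially small term,
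$$\lesssim\Big(e^{-4(\beta-\eta)r}\big(e^{2\beta r}+e^{(4\beta-\ep_1)r}\big)\Big)^{1/2}.$$
By the choice of $\eta$, this is exponentially small if $\ep_0$ is small.

We now apply the admissibility of $\beta$ at scale $\rho_2$. Outside a set of exponentially small measure,
$$\mu(x,\rho_1)\lesssim e^{-4(1-\beta+\eta)r}\rho_0^{1-\beta}=e^{-4\eta r}\rho_1^{1-\beta}.$$
The ratio $r/\ln(1/\rho_1)$ tends to a positive constant. So $\beta-\eta'$ is admissible, for some $\eta'\in(0,\beta_*)$ independent of $\beta$. Taking $\beta$ close to $\beta_*$ gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\psi$ be a Schwartz function whose Fourier transform is supported in $\frac12\le|\xi|\le2$, and let $\psi_R(x)=R\psi(Rx)$. Given a large $R$, choose $d$ such that $R\rho_0$ is comparable to $e^{3r}$. Apply Lemma \ref{model} with $\beta=\ep_1/8$, which is admissible by Lemma \ref{full}.

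Replacing $X$ by $X'$ changes $\mu*\psi_R$, in $L^1(\T)$, by $O(R\rho_0e^{-5r})=O(e^{-2r})$ plus an exponentially small term. Each $\pi$ is carried by an interval of length $\lesssim1$, and $\psi$ decays rapidly. So, by the Cauchy--Schwarz inequality and (\ref{L2}), on average over $\pi$,
$$\|\pi*\psi_{R\rho_0}\|_{L^1(\R)}\lesssim\|\pi*\psi_{R\rho_0}\|_{L^2(\R)}+e^{-r}\lesssim e^{-\ep_1r/4}+e^{-r}.$$
Taking $\ep_0$ small, we obtain $\|\mu*\psi_R\|_{L^1(\T)}\le CR^{-\ep}$ for some $\ep>0$. The Littlewood--Paley series of $\mu$ thus converges in $L^1$, and its sum lies in the Besov space $B^\ep_{1,\infty}(\T)$. This space is contained in $W^{s,1}(\T)$ for $0<s<\min(\ep,1)$, hence in $L^p(\T)$ for some $p>1$.
\end{proof}

\section{Appendix: contraction estimates}

We use the usual distortion estimate, proved by induction on $t$. There is $c_0>0$ such that, if $\sum_{t\ge0}g_t'(p)\le D$, then all the maps $g_t$ are holomorphic on the disc of center $p$ and radius $c_0/D$, and satisfy $|\ln g_t'-\ln g_t'(p)|\le1$ there.

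\begin{proof}[Proof of Proposition \ref{est}]
By Proposition \ref{known}, $\mu$ is the only stationary measure of each $g_l$. So the Ces\`aro averages of the transfer operator of $g_l$, applied to a continuous function, converge uniformly to its $\mu$-integral. Azuma's inequality then gives uniform large deviation bounds for the averages of any continuous function of $(g_t(p),f_{t+1},\dots,f_{t+l'})$ over $t\in l\N$. This proves (i). It also proves (v), by approximating the indicator function of $\mathcal O$ from below.

Item (ii) is the finite time H\"older estimate of Gorodetski, Kleptsyn and Monakov \cite{GKM}, valid for any finitely supported random diffeomorphism without invariant probability measure. It bounds by $C\delta^c$ the probability that $g_n(p)$ lies in a given ball of radius $\delta\ge e^{-cn}$. We decrease $c$ to cover all $u\le n$.

By (i), $\sum_tg_t'(p)\le c_0e^u$ outside an event of probability $Ce^{-cu}$. This gives (iii).

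The lower bound in (iv) follows from (i) and (iii), applied on both sides of $p$. For the upper bound, (i) gives $a\in(0,1)$ and $n_0$ with $\sup_p\E[g_{n_0}'(p)^a]\le\frac14$. Let $D_j=|g_{jn_0}(p)-g_{jn_0}(q)|^a$. There is $\delta>0$ such that $\E D_1\le\frac12D_0$ whenever $D_0\le\delta$. By Proposition \ref{known}, (iii) and compactness, $\ep_j=\sup_{p,q}\E D_j$ tends to $0$. Stopping at the first $i$ with $D_i>\delta$, we get
$$\E D_j\le D_0\Big(2^{-j}+\delta^{-1}\sum_{i\le j}2^{-i}\ep_{j-i}\Big).$$
The factor is less than $1$ for large $j$. By iteration, $\E|g_n(p)-g_n(q)|^a\le Ce^{-cn}$. So, after a small fraction of the $n$ steps, the two points are exponentially close outside an event of exponentially small probability. We then apply (i) and (iii) to the remaining steps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
By (iv), almost surely, the length of the image by $g_n$ of each arc with rational ends tends exponentially fast to $0$ or to $1$. In each partition of $\T$ into such arcs, exactly one arc is of the second kind. These arcs shrink to a point $y_0$, and every compact subset of $\T\setminus\{y_0\}$ is contracted exponentially fast. The distortion estimate then gives the convergence to an analytic function $z_0$ with positive derivative.

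We have $y_1=f_1(y_0)$, so the law of $y_0$ is stationary for $f^{-1}$. It has no atom, since there is no finite orbit. With probability close to $1$, the map $g_n$ sends the complement of a small arc into a small arc. The latter avoids two given points with probability close to $1$, by (ii). So $f^{-1}$ is proximal. Applying the above to $f^{-1}$ gives $x_t$ and $w_t$.

The relations (\ref{equi}) follow from the definitions. The rates of $g_t'(x_0)$ and $1/g_t'(y_0)$ are the Lyapunov exponents of $f$ and $f^{-1}$, which are negative. Finally, the image of $z_0$ is the image of $z_t$ dilated by $1/g_t'(x_0)$. By recurrence it is all of $\R$, and the same argument applies to $w_0$.
\end{proof}

\end{document}
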